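\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Frac}{Frac}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{On Stein fillings of links of cusp singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Stein filling of the link of a cusp singularity is diffeomorphic to a Milnor fibre of the singularity if and only if its first Betti number vanishes. In particular, such fillings have finitely many diffeomorphism types, and exactly one for the hypersurface cusps $T_{p,q,r}$. More generally, a Stein filling of a linear contact torus bundle in which the fibre is homologically essential is diffeomorphic to the complement of an anticanonical cycle in a rational surface. The proof deforms the symplectic form of the filling from convex to concave. The obstruction is a positive current, which we analyse using Lagrangian Floer theory.
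\end{abstract}

\maketitle

\section{Introduction}

Most diffeomorphism classifications of symplectic fillings are obtained by attaching a concave cap and recognizing a rational or ruled surface. This is how McDuff \cite{McD} and Lisca \cite{Li} treated lens spaces, and how Ohta and Ono \cite{OO} treated links of simple elliptic singularities. Golla and Lisca \cite{GL} applied the method to a large family of contact torus bundles, using neighbourhoods of cycles of spheres as caps. Their work was extended by Ding--Li \cite{DL} and Li--Mak--Min \cite{LMM}, while Christian \cite{Ch} related the fillings of virtually overtwisted torus bundles to those of lens spaces.

The method does not reach the links of cusp singularities, which are the torus bundles with monodromy of trace greater than $2$. The Milnor fibre of a cusp has $b_2^+=1$, so any concave cap turns it into a closed manifold with $b_2^+>1$. Restrictions on the Betti numbers of Stein fillings of cusp links were found in \cite{LMM}. Baykur, N\'emethi and Plamenevskaya \cite{BNP} constructed Stein fillings which are neither Milnor fibres nor resolutions, and Kasuya and Oba \cite{KO} showed that every cusp link has infinitely many minimal strong fillings. Our main theorem says that the first Betti number nevertheless singles out the Milnor fibres among all Stein fillings.

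\begin{thm}\label{t:main}
Let $(Y,\xi)$ be the link of a cusp singularity with its canonical contact structure. A Stein filling $W$ of $(Y,\xi)$ is orientation-preserving diffeomorphic to the Milnor fibre of a smoothing of the singularity if and only if $b_1(W)=0$.
\end{thm}

A singularity has finitely many smoothing components, and a hypersurface singularity has exactly one. This gives the following.

\begin{cor}
The Stein fillings of a cusp link with $b_1=0$ have finitely many diffeomorphism types. For $x^p+y^q+z^r+xyz=0$ with $\frac1p+\frac1q+\frac1r<1$, every such filling is diffeomorphic to the Milnor fibre.
\end{cor}

The remaining Stein fillings, such as the deformed minimal resolution, have $b_1=1$. We do not treat them, and we do not address symplectic deformation equivalence.

The proof is an induction that passes through other torus bundles. Given a lattice $\Lambda\subset\R^2$ and $A\in SL(\Lambda)$, let $Y$ be the quotient of $\R^2/\Lambda\times\R$ by $(x,t)\mapsto(Ax,t-\ell)$, where $\ell>0$. We write $F_t$, or just $F$, for a fibre. A contact structure on $Y$ is \textbf{linear} if it is the kernel of a form $\alpha=y(t)\cdot dx$. A \textbf{Looijenga pair} $(X,D)$ is a smooth rational surface with an anticanonical cycle of rational curves. We write $\nu D$ for an open regular neighbourhood of $D$.

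\begin{thm}\label{t:general}
Let $W$ be a Stein filling of a torus bundle with a linear contact structure. If $[F]\neq0$ in $H_2(W;\R)$, then $W$ is orientation-preserving diffeomorphic to $X\setminus\nu D$ for some Looijenga pair $(X,D)$.
\end{thm}

For a cusp link we look for a symplectic form on $W$ to which a neighbourhood of the \emph{dual} cycle can be attached. We prove that if there is none, then $W$ contains a holomorphic disc whose removal gives a smaller filling of another torus bundle.

Several of the ideas come from elsewhere. The duality between taming forms and currents is Sullivan's \cite{Su}; see \cite{OAI} for recent work on taming forms in dimension four. Regularization with a loss measured by Lelong numbers is due to Demailly \cite{De}. Lemma~\ref{l:galois} is inspired by the work of Duval and Sibony on supports of currents \cite{DS}. We use Fukaya's trick \cite{Fu} as in family Floer theory \cite{Ab}, and concave functions of Lagrangian flux appear in \cite{STV}. Section~\ref{s:floer} is guided by mirror symmetry \cite{GHK,HK}: the mirror of a Stein manifold should be algebraic, so it should not contain the neck of an Inoue--Hirzebruch surface.

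Section~\ref{s:caps} constructs the caps. Section~\ref{s:currents} shows that a current with suitable boundary yields either a cap or a disc. Section~\ref{s:floer} proves that such a current exists. Section~\ref{s:fillings} carries out the induction and proves both theorems.

\section{Symplectic caps}\label{s:caps}

Here we prove Theorem~\ref{t:general} whenever a cap is available. From now on $(W,J)$ is a Stein filling of a linear contact torus bundle $(Y,\xi)$ with $[F]\ne0$ in $H_2(W;\R)$. We fix a strictly plurisubharmonic defining function $\varphi\le0$ such that $\lambda=d^c\varphi$ restricts to $\alpha$ on $Y$, and we put $\om=d\lambda$.

\begin{lemma}\label{l:c1}
We have $2c_1(W)=0$.
\end{lemma}

\begin{proof}
Attach a collar $Y\times[0,1]$ with $\lambda=e^s\alpha$. Since $[F]\neq 0$, there is a closed form $\sigma$ which on the collar is the pullback of a form on $Y$ that is invariant under fibre translations and positive on the fibres. Put
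\[
\om_\pm=\pm d(h(s)\lambda)+\ep\sigma+d(f(s)\,dt).
\]
Here $h$ decreases from $1$ to $0$ inside the collar, while $f$ vanishes on $W$ and is nondecreasing. If $\ep$ is small and $f'$ is large wherever $h\ne1$, both forms are symplectic. They agree near the outer boundary, where the fibres are symplectic. So they extend over a common cap \cite{El}, and by fibre sums we may assume that the resulting closed manifold has $b_2^+>1$.

The difference $K_+-K_-$ of the canonical classes is dual to a class in $H_2(W)$, on which $\om_+$ and $\om_-$ agree. By Taubes \cite{Ta}, $(K_+-K_-)\cdot\om_+\ge0$ and $(K_--K_+)\cdot\om_-\ge0$, with equality only if $K_+=K_-$. Hence $K_+=K_-$. These classes restrict to $\mp c_1(W)$.
\end{proof}

For a Looijenga pair, $\partial\nu D$ is a torus bundle whose fibre is a torus around a node. In its infinite cyclic cover the meridians of consecutive components of $D$ form oriented bases of $H_1(F)$. The cones they span fill an open, monodromy-invariant sector, possibly of infinite angle. We call the primitive vectors of this sector, and their negatives, \textbf{meridians}. Up to sign, each is the meridian of a component after some blowups at nodes, which do not change $X\setminus\nu D$. Blowing up a smooth point of a component adds a $2$--handle to $X\setminus\nu D$. The handle is attached along the meridian of that component, with framing $-1$ relative to the fibre \cite{Sy,HK}.

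We call $W$ \textbf{standard} if there is an orientation-preserving diffeomorphism $W\to X\setminus\nu D$ which takes fibres to fibres, and closed leaves of their characteristic foliations to meridians.

As $t$ runs through $\R$, the covector $y(t)$ turns monotonically. If the total angle is infinite we call $\xi$ \textbf{wide}. Otherwise the two limiting rays are fixed by the monodromy, and no ray between them is. Then $y$ sweeps out either a half-plane, and we call $\xi$ \textbf{parabolic}, or a quadrant bounded by eigenlines, and we say that $\xi$ is of \textbf{cusp type}.

All our caps have the following form. We extend a symplectic form taming $J$ over a region of $(\R^2)^*\times\R^2/\Lambda$ modulo the monodromy, with the form $\sum dy_i\wedge dx_i$. Then we perform a symplectic cut along an invariant Delzant polygon or an invariant line in the $y$--plane \cite{Sy}. This gives a closed symplectic manifold $X$ containing a cycle of spheres or a torus $D$, with $X\setminus\nu D\cong W$. A torus will always have $D^2>0$.

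\begin{lemma}\label{l:rational}
Such a pair $(X,D)$ is diffeomorphic to a rational surface with an anticanonical divisor.
\end{lemma}

\begin{proof}
On the cap, the Lagrangian fibration gives a section of the anticanonical bundle with divisor $D$. By Lemma~\ref{l:c1}, the class $b=c_1(X)-[D]$ therefore comes from $H_2(Y;\Q)$. It has zero square and zero area, so $c_1(X)$ has positive area. By \cite{Liu}, $X$ is a blowup of a rational or ruled surface. Then $b_2^+(X)=1$, which forces $b=0$.

If $X$ were irrationally ruled, we would have $D^2\le0$, and $D$ would have degree $2$ over the base. The first excludes the torus and the second excludes the cycle. So $X$ is rational. Finally, every symplectic pair $(X,D)$ with $[D]=c_1(X)$ is deformation equivalent to a K\"ahler pair \cite{LM}.
\end{proof}

\subsection*{Wide and parabolic structures}

\begin{prop}\label{p:easy}
If $\xi$ is wide or parabolic, then $W$ is standard.
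\end{prop}

\begin{proof}
Suppose $\xi$ is wide. The symplectization fibres over the universal cover of $(\R^2)^*\setminus0$ modulo the monodromy. Choose finitely many rational lines far from the origin whose translates meet every ray. Each ray meets only finitely many translates, so they cut out an invariant convex polygon. Resolve its corners and apply Lemma~\ref{l:rational}. The conormals of the polygon turn through an infinite angle, so all primitive classes are meridians.

Suppose $\xi$ is parabolic. Cut along a line parallel to the boundary of the half-plane. After a deformation we get $W\cong X\setminus\nu E$, where $E$ is a smooth anticanonical curve in a del Pezzo surface. The fibre $F$ is the circle bundle over an essential simple curve $\gamma\subset E$. A general anticanonical pencil has monodromy group $SL_2(\Z)$, so $E$ degenerates to a nodal curve $D$ with vanishing cycle $\gamma$.

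By the nodal trade \cite{Sy}, $W$ is obtained from $X\setminus\nu D$ by attaching a $(-1)$--framed handle along a curve in a fibre. The meridians of $D$ satisfy $v_{i-1}+v_{i+1}=(2-D^2)v_i$, so they turn through an infinite angle. The handle is therefore realized by blowups. The sector of the resulting pair is open and invariant under a parabolic map, so it contains an open half-plane bounded by the eigenline. No closed leaf lies in the eigenline, so $W$ is standard.
\end{proof}

\subsection*{Structures of cusp type}

In eigencoordinates we may assume that
\[
A=\operatorname{diag}(e^\ell,e^{-\ell}),\qquad \alpha=e^t dx_1+e^{-t}dx_2 .
\]
Canonical contact structures of cusp links have this form \cite{Ka}. Let $\cZ$ be the space of closed $2$--forms on $W$ which vanish on every fibre. Each $\beta\in\cZ$ satisfies
\[
\beta|_Y=d\big(y_1(t)dx_1+y_2(t)dx_2+g\,dt\big)
\]
for a function $g$ on $Y$ and a unique pair $(y_1,y_2)$ such that $e^{-t}y_1$ and $e^ty_2$ are $\ell$--periodic. We call this pair the \textbf{flux} of $\beta$. The flux of $\om$ lies in the first quadrant. We would like to move it out.

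\begin{prop}\label{p:cross}
If some $\beta\in\cZ$ tames $J$ and has $y_2<0$ everywhere, then $W$ is standard.
\end{prop}

\begin{proof}
Let $\gamma$ be the primitive of $\beta|_Y$ above. Choose $\delta>0$ such that $f=-e^ty_2-\delta$ is positive, and put $\gamma_s=\gamma+s(f\alpha-g\,dt)$. Since $\beta$ tames $J$, we have $\alpha\wedge\beta>0$ on $Y$. The same holds for the fibrewise average $\bar\beta$. Hence
\[
\alpha\wedge d\gamma_s=(1-s)\,\alpha\wedge\beta+s\,\alpha\wedge\bar\beta+sf\,\alpha\wedge d\alpha>0 .
\]
The total differential of $\gamma_s$ on $Y\times[0,1]$ has square $2f\,ds\wedge\alpha\wedge d\gamma_s$. So it extends $\beta$ symplectically.

At $s=1$ we have $\gamma_1=\Gamma(t)\cdot dx$, with $\Gamma_2=-\delta e^{-t}$ and $e^{-t}\Gamma_1'-e^t\Gamma_2'>0$. Thus $\Gamma_1'>0$, and so $\Gamma_1>0$. The curve $\Gamma$ is an invariant graph in the quadrant $\{y_1>0>y_2\}$. The outward direction $(e^t,e^{-t})$ points into the region between $\Gamma$ and the axes.

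Take the boundary of the convex hull of the points of the dual lattice in this quadrant. Resolve its corners, and scale it down until it lies in that region. Now apply Lemma~\ref{l:rational}. The conormals of the polygon fill the quadrant $\{v_1>0>v_2\}$, which contains the directions $(e^{-t},-e^t)$ of all leaves.
\end{proof}

\section{Positive currents}\label{s:currents}

This section studies the obstruction to the hypothesis of Proposition~\ref{p:cross}. Here and in Section~\ref{s:floer}, $\xi$ is of cusp type. By approximation and Gray's theorem, we may assume that $W$ lies in a larger Stein manifold, and that its boundary and the identification with $Y$ are real analytic.

The map $H_1(Y)\to H_1(W)$ is onto and $[F]\neq0$, so $b_1(W)=0$. Since $A-1$ is invertible, the boundary map $H_2(Y,F_t;\Q)\to H_1(F_t;\Q)$ is an isomorphism. This gives a splitting
\begin{equation}\label{e:split}
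H_2(W,F_t;\Q)=\Lambda_\Q\oplus H,\qquad H=H_2(W;\Q)/[F].
\end{equation}
The monodromy acts through $A$ on the first summand and trivially on the second. The Maslov class of $F_t$ vanishes: on $\Lambda_\Q$ because it is $A$--invariant, and on $H$ by Lemma~\ref{l:c1}.

For distinct fibres there is an intersection pairing between $H_2(W,F_t)$ and $H_2(W,F_{t'})$. On the summands $\Lambda_\Q$ it is $\det(Bv,v')$, with $B$ an invertible diagonal matrix. To see this, represent the classes by cylinders running once around $Y$. Self-intersections are defined by moving the boundary to a nearby fibre.

A positive $(1,1)$--current $S$ supported in $W$ is \textbf{bounded by $F_t$} if $S(d\theta)=0$ whenever $\theta|_{F_t}=0$. It then has a class in $H_2(W,F_t;\R)$. We write $(v_1(S),v_2(S))$ for the component of this class in $\Lambda_\R=\R^2$.

A neighbourhood of $F=F_{t_0}$ is biholomorphic to a neighbourhood of the real torus in $\C^2/\Lambda$. Let $p$ be the imaginary part and $\iota$ the conjugation. We also use analytic coordinates $(x,t,s)$ near $F$ in which $W=\{s\le0\}$.

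\begin{lemma}\label{l:reflect}
Let $S$ be bounded by $F$. Then $\supp S\cap Y\subset F$, and $|t-t_0|\le C|s|$ on $\supp S$ near $F$. The mass of $S$ within distance $r$ of $F$ is $O(r)$. The current $\widehat S=S-\iota_*S$ is closed and positive near $W$, and its part in $W$ is $S$.
\end{lemma}

\begin{proof}
A strictly plurisubharmonic function $u$ vanishing on $F$ is nonpositive on $\supp S$. Indeed, $S(dd^cf(u))=0$ for every convex increasing $f$ vanishing near $(-\infty,0]$. Apply this to $\varphi+\ep g$, where $g$ vanishes on $F$ and $\ep$ is small. The first two claims follow.

Let $u$ be a smooth convex function of $p$ which equals $|p|^2$ for $|p|\le r$ and has gradient $O(r)$. Let $\chi$ be a fixed cutoff near $F$. Then $S(\chi\,dd^cu)=-S(d\chi\wedge d^cu)=O(r)$, which gives the mass bound.

The current $\widehat S$ is closed because $\theta-\iota^*\theta$ vanishes on $F$ for every $\theta$. Since $\iota$ acts by $-1$ on the normal bundle of $F$, it maps $\supp S\setminus F$ outside $W$.
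\end{proof}

\begin{lemma}\label{l:smooth}
Let $S$ be bounded by $F$, with $v_1(S)<0$. There are constants $c,C>0$, a compact set $Z\subset\operatorname{int}W$, and forms $\beta_r\in\cZ$ for small $r>0$, such that:
\begin{enumerate}
\item the flux of $\beta_r$ satisfies $e^ty_2\le-c$;
\item $\beta_r\ge-(r+C\nu_r)\,\om$ on complex lines, where $\nu_r(z)=r^{-2}\|S\|(B(z,Cr))$ for $z\in Z$ and $\nu_r=0$ elsewhere;
\item $S(\beta_r)=[S]\cdot[S]+O(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose vector fields $X_1,\dots,X_N$ which are holomorphic near $F$, tangent to $F$, and span the tangent space at every point off $F$. Near $F$ we can use complexifications of analytic fields on $F$ with spanning $1$--jets, the first two being the translations. Choose a smooth family of diffeomorphisms $\kappa_{\tau,\sigma}$ which are holomorphic near $F$, with $\kappa_{0,0}=\mathrm{id}$ and $\kappa_{\tau,\sigma}(x,t_0,0)=(x,t_0+\tau,\sigma)$. Put
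\[
\psi=\kappa_{\tau,\sigma}\circ\exp\Big(\sum a_iX_i\Big).
\]
Let $P$ be the average of $\psi_*\widehat S$ over $|a|\le r$, $\tau\in[r,2r]$ and $|\sigma|\le\rho$, taken with rescaled bump functions. Here $\rho\ll r$. The family is submersive, so $P$ is a smooth closed form. It vanishes near $F$, and $S(P)=[S]\cdot[S]$.

On a fixed neighbourhood of $F$ the maps $\psi$ are holomorphic, so $P\ge0$ there. On the rest of $W$, the form $P$ is supported in a fixed compact set $Z\subset\operatorname{int}W$. There the point $\psi(z')$ is distributed with density $O(r^{-4})$ in $B(z',Cr)$, and $\psi$ tilts complex lines by an angle $O(r)$.

Let $\Pi$ be a unit simple bivector obtained by such a tilt, and let $L$ be a unit complex line. The self-dual and anti-self-dual parts of both have norm $1/\sqrt2$, and their self-dual parts make an angle $O(r)$. Hence
\[
\Pi\wedge L=\langle\Pi^+,L^+\rangle-\langle\Pi^-,L^-\rangle\ge-Cr^2 .
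\]
It follows that $P\ge-C\nu_r\om$.

Now fix $r$ and let $\rho\to0$. We claim that $P|_Y$ stays bounded in $C^\infty$. For fixed $a_3,\dots,a_N$, solve $\psi(z')=z$ for $(a_1,a_2,\tau,\sigma)$. If $z\in Y$ and $z'\in F$, then $\sigma=0$. So $\sigma$ and all its derivatives along $Y$ are $O(\operatorname{dist}(z',F))$. By Lemma~\ref{l:reflect}, we also have $|\sigma|\ge c\operatorname{dist}(z',F)$ on $\supp\widehat S$. Thus each derivative of $P|_Y$ is the integral of a function of size $O(1/\rho)$ over a set of mass $O(\rho)$. This proves the claim.

When $\sigma=0$, the part of $\psi_*\widehat S$ in $W$ is $\psi_*S$, and there is no mass on $Y$. By Stokes' theorem, $P|_Y$ therefore converges to the form $P_0$ for which $\int_YP_0\wedge\theta$ is the average of $S(d\psi^*\theta)$ at $\sigma=0$. This average is zero if $\theta$ vanishes on the fibres. So $P_0$ vanishes on the fibres.

The form $P|_Y-P_0$ is exact and tends to zero in $C^\infty$. For small $\rho$ we can thus subtract from $P$ an exact form of norm less than $r$, and obtain $\beta_r$ with $\beta_r|_Y=P_0$. This gives (2) and (3).

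Finally, take $\theta=f(t)dx_1$. We find that $y_2'$ is $-v_1(S)$ times a nonnegative bump function of fixed positive integral, extended equivariantly. Since $y_2(t)\to0$ as $t\to\infty$, (1) follows.
\end{proof}

\begin{prop}\label{p:alternative}
Suppose that a fibre $F$ bounds a current $S$ with $v_1(S)<0$. Then either the hypothesis of Proposition~\ref{p:cross} holds, or $F$ bounds an embedded holomorphic disc $\Delta$, transverse to $Y$, with $v_1(\Delta)<0$.
\end{prop}

\begin{proof}
Suppose that hypothesis fails. Associate to $\beta\in\cZ$ its values on unit complex lines, together with the function $-e^ty_2$ on the circle. The resulting linear space contains no strictly positive function. The Hahn--Banach theorem gives a positive current $T$ on $W$ and a measure $\mu\ge0$ on the circle, not both zero, such that
\[
T(\beta)=\int e^ty_2\,d\mu\qquad\text{for all }\beta\in\cZ .
\]
Taking $\beta=\om$ shows that $\mu\ne0$. The current $T$ is closed in the interior of $W$, so it has no atoms there.

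By Siu's theorem \cite{Siu}, $\widehat S$ is a convergent sum of positive multiples of curves and of a closed positive current whose Lelong numbers vanish off a countable set. Let $u$ be an injective parametrization of a branch of one of these curves at a point of $F$. By Lemma~\ref{l:reflect}, there is a real linear form $l$ such that $\operatorname{Im}l(u)=0$ implies $\operatorname{Im}u=0$. In a suitable coordinate $l(u)=l(u(0))+\zeta^n$. Schwarz reflection gives $u(\zeta)=u(e^{2\pi i/n}\zeta)$, so $n=1$. The branch is therefore smooth, real, and transverse to $Y$.

So each curve meets $W$ in finitely many irreducible compact curves with boundary on $F$. All summands of $S$ are then bounded by $F$, and one of them has $v_1<0$. Replace $S$ by that summand, and take the forms $\beta_r$ of Lemma~\ref{l:smooth}. By (1), $T(\beta_r)$ is bounded above by a negative constant. The functions $\nu_r$ are uniformly bounded, and they tend to zero wherever the Lelong number of $S$ vanishes. If this holds off a countable set, (2) gives $\liminf T(\beta_r)\ge0$, a contradiction.

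Hence $S$ is an irreducible curve. Write $T=mS+T'$, where $m\ge0$ and $T'\ge0$ has no mass on $S\cap\operatorname{int}W$. Then $\liminf T'(\beta_r)\ge0$, and (3) gives $[S]\cdot[S]<0$.

Glue a neighbourhood of $S\cup F$ to its complex conjugate using $\iota$. The double of $S$ is a compact curve of square $2[S]\cdot[S]$. Its Chern number is the Maslov index of $S$, which is zero. The adjunction formula reads
\[
[S]\cdot[S]=-\chi(\Sigma)+\delta,
\]
where $\Sigma$ is the normalization of $S$, and $\delta\ge0$ vanishes only if the double is smooth. So $S$ is an embedded disc.
\end{proof}

Let $\mathbf a=((0,1),0)$ in the splitting \eqref{e:split}, tensored with $\R$. The next lemma uses the irrationality of the eigenlines of $A$.

\begin{lemma}\label{l:galois}
At most one fibre bounds a current of class $\mathbf a$.
\end{lemma}

\begin{proof}
Suppose that distinct fibres $F,F'$ bound such currents $S,S'$. Then $[S]\cdot[S']=0$. By Cartan's Theorem A, there are finitely many holomorphic vector fields whose $1$--jets span at every point near $W$. Average $\widehat S'$ over the small flows of their linear combinations. The result is a smooth closed form $P\ge0$ which vanishes near $F$. The flows move both points and tangent lines submersively, so $P$ is strictly positive near $\supp S'$. Since $S(P)=[S]\cdot[S']=0$, the supports of $S$ and $S'$ are disjoint.

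Choose disjoint compact submanifolds $U$ and $U'$ which are neighbourhoods of $\supp S\cup F$ and $\supp S'\cup F'$. The image of $H_2(U,F;\R)$ in $H_2(W,F;\R)$ is a rational subspace. It contains $\mathbf a$ and pairs to zero with $[S']$. The line through $(0,1)$ is irrational, so this subspace contains all of $\Lambda_\R$. But $((1,0),0)$ pairs nontrivially with $\mathbf a$, a contradiction.
\end{proof}

\section{Finding a current}\label{s:floer}

We now show that the hypothesis of Proposition~\ref{p:alternative} always holds.

\begin{thm}\label{t:current}
Some fibre bounds a current $S$ with $v_1(S)<0$.
\end{thm}

No virtual techniques are needed, because a Maslov zero Lagrangian surface bounds no holomorphic discs for a generic almost complex structure.

\subsection*{Thimbles and tori}

Let $\widehat W$ be the completion of $W$. Off the skeleton we write $\lambda=r\alpha$. Extend $J$ and $\varphi$ so that $\lambda=d^c\varphi$, with $J$ compatible with $\om$ and cylindrical at infinity. All almost complex structures used to define Floer complexes will be cylindrical at infinity and close to $J$. In particular, they admit no holomorphic spheres. We work over $k=\overline{\mathbb F}_2$.

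By \cite{GP}, $\widehat W$ is the completion of a Lefschetz fibration. Let $\mathcal W$ be its partially wrapped Fukaya category, stopped at a fibre at infinity. We use the following facts from \cite{GPS1,GPS2}.
\begin{itemize}
\item A positive isotopy of exact conical Lagrangians from $E$ to $E'$ has a continuation element in $HF(E',E)$. The category $\mathcal W$ is obtained from a directed Floer category $\mathcal O$ by inverting the continuation elements of isotopies that avoid the stop.
\item The thimbles $E_1,\dots,E_m$ of a distinguished basis form a full exceptional collection in $\mathcal W$. Say that $E'$ is \textbf{behind} them if they can be wrapped up to the stop without crossing $E'$ at infinity. In that case the morphisms from $E_i$ to $E'$ in $\mathcal W$ are computed in $\mathcal O$.
\end{itemize}
The thimbles generate $H_2(W,Y)$. So we may choose a thimble $E_0$ behind them with $E_0\cdot F\ne0$. Let $\cA$ be the directed $A_\infty$--category on $E_1,\dots,E_m,E_0$, in which a polygon is weighted by its class $z^h\in k[H]$. Classes of polygons are defined, here and below, by choosing base paths and rational capping chains at the intersection points. This is possible because $b_1(W)=0$.

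Write classes in $H^2(W,F_t;\R)$ as $w=(y,e)$, dually to \eqref{e:split}. Choose closed forms $\eta_e$ on $\widehat W$ representing $e$ and depending linearly on it. We require them to vanish near the $E_i$ and to be translation invariant at infinity. Fix a small open ball $\mathcal B$ of classes $e$ around zero. For $e\in\mathcal B$, the form $\om_e=\om+\eta_e$ tames all structures close to $J$.

Let $K_t$ be the set of classes $w$, with $e\in\mathcal B$, of closed forms on $W$ which tame $J$ and vanish on $F_t$. It is convex, and the condition $w\in K_t$ is open in $(t,w)$. By the Hahn--Banach theorem, as in \cite{Su},
\begin{equation}\label{e:dual}
w\in K_t\iff e\in\mathcal B\text{ and }w([S])>0\text{ for all }S\neq0\text{ bounded by }F_t .
\end{equation}

\begin{lemma}\label{l:tori}
Each $w\in K_t$ determines a Lagrangian torus $L_{t,w}$ in $(\widehat W,\om_e)$, up to Hamiltonian isotopy. It is smoothly isotopic to $F_t$, and the relative class of $\om_e$ is $w$. If $w\in K_t$ for all $t$ in an interval, the corresponding tori are Hamiltonian isotopic.
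\end{lemma}

\begin{proof}
Write a form of class $w$ as $\eta_e+d\theta$ near $W$, and consider
\[
\eta_e+d(\chi\theta)+d(f(\varphi)\lambda),
\]
where $\chi$ is a cutoff equal to $1$ near $W$. Let $f$ vanish on $W$ and increase rapidly just outside it. On the cylindrical end let $f$ return to $1$, keeping $(rf)'\ge\frac12$. The resulting form tames $J$ and vanishes on $F_t$. It differs from $\om_e$ by the differential of a compactly supported form.

Such primitives form a convex set. Moser's isotopy to $\om_e$ takes $F_t$ to the required torus. Varying the choices, or $t$, gives a Lagrangian isotopy along which the relative class is constant. Since $H^1(W;\R)=0$, this isotopy is Hamiltonian.
\end{proof}

\subsection*{Modules}

For a rational simplicial cone $\sigma\subset H^2(W,F;\R)$ of full dimension, let $R_\sigma$ be the ring of series $\sum c_az^a$ with $c_a\in k$ and $a\in H_2(W,F;\Q)$. We require the exponents to have bounded denominators and to lie in a translate of the dual cone.

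This ring is a union of rings $k[[z_1,\dots,z_n]][z_1^{-1},\dots,z_n^{-1}]$, which are factorial. Enlarging the denominators or shrinking $\sigma$ gives flat extensions, because completions of Noetherian rings are flat. So coprime elements remain coprime.

Let $R_w$ be the union of the $R_\sigma$ with $w\in\operatorname{int}\sigma$. For $0\ne g\in R_w$ put
\[
\val g\,(w')=\min\{w'(a):c_a\ne0\}.
\]
Near $w$ this is the minimum of finitely many linear functions. It is linear if $g$ is a unit. Let $\mathfrak m$ be the set of series with positive valuation at $w$.

Take $L=L_{t,w}$ transverse to the $E_i$. Simple discs on $L$ have index $-1$. So a generic structure $J_L$ admits no nonconstant discs on $L$ \cite{La}. Count polygons with one side on $L$, using $J_L$ along that side, and weight each polygon by its class. This makes the complexes $CF(E_i,L)$ into an $\cA$--module $M(L)$.

\begin{lemma}\label{l:modules}
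The module $M(L)$ is defined over $R_w$, and the same series define $M(L_{t,w'})$ for $w'$ near $w$. A Hamiltonian isotopy of $L$, or a change of choices, changes $M(L)$ by a quasi-isomorphism and a substitution
\[
z^a\longmapsto\rho(\partial a)\,z^a,\qquad\rho\in\operatorname{Hom}(\Lambda_\Q,1+\mathfrak m).
\]
\end{lemma}

\begin{proof}
Each $w'=(y',e')$ near $w$ is represented by a form $\om_{e'}+d\theta$ vanishing on $L$, with $\theta$ small and compactly supported away from the $E_i$. This form tames all the structures used. By Gromov compactness, only finitely many rigid polygons have bounded $w'$--area. So the coefficients lie in $R_w$. Moser's isotopy to $\om_{e'}$ fixes the $E_i$ and takes $L$ to $L_{t,w'}$. This proves the first sentence. The same argument gives convergence of the maps below.

Suppose that $J_L$ is kept fixed, or is carried along by a short Hamiltonian isotopy. Then no discs appear, and the usual continuation map is a quasi-isomorphism. It remains to replace $J_L$ by another generic structure.

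Use the new structure on a small push-off $L'$ of $L$ by a perfect Morse function. Give $L'$ the local system $\rho$, with holonomies $\rho_1,\rho_2$. The complex $CF(L,L')$ has one generator $x_0$ of degree $0$ and two generators $x_1,x_2$ of degree $1$. Strips of small area correspond to gradient lines. After rescaling the generators by monomials, we therefore have
\[
dx_0=\sum_{i=1,2}\big(\rho_i-1+h_i(\rho)\big)x_i,
\]
where every term of $h_i$ has positive valuation. Successive approximation gives $\rho_i\in1+\mathfrak m$ with $dx_0=0$. The group $1+\mathfrak m$ is uniquely divisible, so $\rho$ extends to $\Lambda_\Q$.

Multiplication by $x_0$ is now a module homomorphism from $M(L)$ to $M(L')$ twisted by $\rho$. Its linear term is the bijection given by thin triangles, plus terms of higher area. So it is a quasi-isomorphism.
\end{proof}

Note that these substitutions fix $k[H]$ and preserve valuations near $w$. From now on we forget gradings.

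For all but countably many $t$, the class of $\alpha|_{F_t}$ is injective on $\Lambda$. Fix such a fibre $F$, and change coordinates so that $t=0$. The class of $\om$ is then $w_0=((1,1),0)$. Let $\mathbb K$ be the algebraic closure of $k(H)=\Frac k[H]$. Let $\Omega=\mathbb K((q^\R))$ be the Hahn field, which is algebraically closed. The map $z^{(v,h)}\mapsto q^{v_1+v_2}z^h$ embeds $R_{w_0}$ in $\Omega$.

\begin{lemma}\label{l:nonconstant}
Over $\Omega$, the module $M=M(F)$ is not quasi-isomorphic to $M_0\otimes\Omega$ for any finite-dimensional $\cA$--module $M_0$ over $\mathbb K$.
\end{lemma}

\begin{proof}
Rescale the generators so that the exponent of $q$ attached to a polygon is the integral of $\lambda$ over its side on $F$. This exponent differs from the area by values of primitives of $\lambda$ on the other sides. We will add two exact Lagrangians to $\cA$, depending on a parameter $\kappa$, with uniformly bounded primitives. All module operations then have valuation at least $-C$. Here and below $C$ is independent of $\kappa$.

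Let $E^\kappa$ be the image of $E_0$ under the time $\kappa$ flow of the Hamiltonian $r$, smoothed where $r\le1/\kappa$. This flow preserves $F$, on which it is the Reeb flow. We claim that the continuation isomorphism
\[
HF(E_0,F)\longrightarrow HF(E^\kappa,F)
\]
is induced by a chain map of valuation at least $\kappa-C$. Pull the continuation strips back by the flow. They become holomorphic strips between $E_0$ and $F$. Along $F$ the almost complex structures are conjugate to $J_F$, so there is no bubbling. These strips define a map of valuation at least $-C$, with a homotopy inverse of the same kind. Undoing the pullback adds a Reeb arc of length $\kappa$ to the side on $F$, and so multiplies the map by $q^{\pm\kappa}$. The sign is positive for large $\kappa$, because the same isomorphism is induced by a module operation. This proves the claim.

Wind the vanishing path of $E_0$ repeatedly around the circle at infinity. The resulting positive isotopy has speed bounded below, so it is cofinal among all wrappings of $E_0$ \cite{GPS1}. Hence there is a positive isotopy, possibly crossing the stop, from $E^\kappa$ to a thimble $E'$ behind $E_1,\dots,E_m$. Applying the backward Liouville flow, we make the primitive on $E'$ small.

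Successive evaluation maps give a twisted complex $X$ in $E_1,\dots,E_m$ and a morphism $X\to E'$, both over $k[H]$, whose cone $N$ is right orthogonal to these thimbles. Set all $z^h$ equal to $1$. Then $N$ vanishes in $\mathcal W$. The module $M$ extends to $\mathcal O$ and inverts continuation elements, so $M(N)$ is acyclic. The rank of a differential can only drop under specialization. So $M(N)$ is acyclic over $\Omega$ as well.

Let $b$ be the composition $X\to E'\to E^\kappa\to E_0$. It is a morphism of twisted complexes over the \emph{fixed} category $\cA$, with coefficients in $\mathbb K$. The induced map
\[
b^*\colon H(M(E_0))\longrightarrow H(M(X))
\]
is an isomorphism, and it comes from a chain map of valuation at least $\kappa-C$. Its source is nonzero, because $E_0\cdot F\neq0$.

Suppose that $M_0$ exists. Fix homotopy inverse module maps between $M$ and $M_0\otimes\Omega$. They have finitely many coefficients. So they have valuation at least $-C$ on every twisted complex over $\mathbb K$. Take $0\ne x\in H(M_0(E_0))$. The class $b^*x$ is nonzero and defined over $\mathbb K$. For large $\kappa$ it also has a representative of positive valuation in $M_0(X)\otimes\Omega$. Taking the coefficient of $q^0$ shows that $b^*x=0$, a contradiction.
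\end{proof}

\subsection*{A concave function}

\begin{proof}[Proof of Theorem~\ref{t:current}]
Suppose that $v_1(S)\ge0$ for every current bounded by a fibre. We will show that the fibre $F=F_0$ fixed above bounds a current of class $\mathbf a$. Since there are many such fibres, this contradicts Lemma~\ref{l:galois}.

Suppose that it does not. The currents bounded by $F$ with $S(\om)=1$ form a compact set, so the classes of currents form a closed convex cone. Separate $\mathbf a$ from this cone and use \eqref{e:dual}. We obtain
\begin{equation}\label{e:beyond}
w^*=(y^*,e^*)\in K_0\quad\text{with}\quad y_2^*<0 .
\end{equation}

For $\tau\ge0$ put $w_\tau=((e^\tau,e^{-\tau}),0)$. If $t\le0$, then $w_\tau$ is a positive multiple of the class $((e^t,e^{-t}),0)$ of $\om$, plus a nonnegative multiple of $((1,0),0)$. By our assumption and \eqref{e:dual}, $w_\tau\in K_t$. So a neighbourhood of $w_\tau$ lies in $K_t$ for all $t\in[-\ell,0]$. Since $F_{-\ell}=F_0$, Lemma~\ref{l:tori} shows that
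\begin{equation}\label{e:loop}
L_{0,w}\text{ and }L_{0,Aw}\text{ are Hamiltonian isotopic for $w$ near }w_\tau .
\end{equation}
Here $Aw=((e^\ell y_1,e^{-\ell}y_2),e)$, and the isotopy acts on \eqref{e:split} by the monodromy.

\emph{Step 1: an invariant of the modules.} Since $\cA$ is directed, a minimal module of given dimensions has finitely many structure constants. Such modules, together with the values of the finitely many monomials $z^h$ occurring in $\cA$, form an affine variety over $k$. Quasi-isomorphism classes are the orbits of a connected algebraic group of $A_\infty$ coordinate changes.

A minimal model of $M(L_{0,w})$ is a point of this variety over $\Frac R_w$. Let $V$ be the closure over $k$ of its orbit. It is irreducible, and by Lemma~\ref{l:modules} it does not depend on $w\in K_0$. By Rosenlicht's theorem \cite{Ro}, finitely many invariant rational functions separate the orbits in a dense invariant open subset of $V$. Our point lies in that subset, so each of these functions has a value in $\Frac R_w$.

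Suppose that all the values at $w_0$ lay in $k(H)$. Then the orbit of $M(F)$ would contain a point over $\mathbb K$, contrary to Lemma~\ref{l:nonconstant}. So some invariant $f$ has a nonconstant expansion in $k(H)((q^\R))$. Subtract its constant term. Then, near $w_0$, the restriction of $\val f$ to the plane $e=0$ is a nonzero linear function.

\emph{Step 2: the function $G$.} Near each $w\in K_0$ write $f=g/h$ with $g,h$ coprime. The germ of $\val g+\val h$ is concave and well defined up to linear functions. Since $K_0$ is convex, these germs glue to a concave function $G$ on $K_0$. Locally it is a minimum of finitely many linear functions, which we call its pieces.

By \eqref{e:loop} and Lemma~\ref{l:modules}, near the connected curve $\{w_\tau\}$ we have
\[
\val f\,(Aw)=\val f\,(w),\qquad G(Aw)=G(w)+l_*(w)
\]
for a single linear function $l_*$. No nonzero linear function of $y$ is $A$--invariant. So $\val f$ is not linear on the plane $e=0$ along the whole curve. Hence, at some point $w_\tau$, the function $G$ has two pieces with different restrictions to that plane. Both pieces take the value $G(w_\tau)$ at $w_\tau$. Their coefficients of $y_2$ therefore differ.

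\emph{Step 3: the contradiction.} Since $A-1$ is invertible, we may subtract a linear function from $G$ so that $l_*$ depends only on $e$. Let $c_1y_1+c_2y_2+l(e)$ be any piece of $G$ at $w_\tau$. For every $n\ge0$, the function
\[
c_1e^{-n\ell}y_1+c_2e^{n\ell}y_2+l(e)+n\,l_*(e)
\]
is a piece of $G$ at $A^nw_\tau$. By concavity it is at least $G$ on all of $K_0$. Let $n\to\infty$. Evaluating at $w_0$ gives $c_2\ge0$. Evaluating at the class $w^*$ of \eqref{e:beyond} gives $c_2\le0$. So $c_2=0$ for every piece at $w_\tau$, contradicting Step~2.
\end{proof}

\section{Fillings}\label{s:fillings}

It remains to remove the disc and run the induction.

\begin{lemma}\label{l:remove}
Let $\Delta$ be a disc as in Proposition~\ref{p:alternative}. The complement $W^-$ of a neighbourhood of $\Delta$ is a Stein filling of a linear contact torus bundle $(Y^-,\xi^-)$. Smoothly, $W$ is obtained from $W^-$ by attaching a $2$--handle along a closed leaf in a fibre, with framing $-1$. The same class of $\Lambda$ is a closed leaf in $Y$.
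\end{lemma}

\begin{proof}
The curve $\partial\Delta\subset F_t$ is embedded and positively transverse to the linear characteristic foliation. So it is transversely isotopic to a linear curve. Its class satisfies $v_1<0$ and $e^tv_1+e^{-t}v_2>0$. Increase $t$ until the last expression vanishes. This shows that $\partial\Delta$ is the positive transverse push-off of a closed leaf $L$. Since $[\Delta]\cdot[\Delta]=-1$, the framing given by $\Delta$ is the contact framing of $L$ plus one.

Choose holomorphic coordinates $(z,u)$ near $\Delta$ in which $\Delta=\{|z|\le1,\ u=0\}$. Let $\chi$ be a smooth, convex, unbounded function vanishing on $(-\infty,0]$. For small $\ep$ put
\[
W^-=\{\varphi+\chi(\log(\ep/|u|))\le0\}.
\]
This is a smooth strictly pseudoconvex domain, hence a Stein domain.

To identify its boundary, interpolate linearly near $\Delta$ between $\varphi$ and $|z|^2+|u|^2-1$. The boundaries remain smooth and strictly pseudoconvex. In the final model the new solid torus is rotationally symmetric. Its characteristic slope turns monotonically past the old meridian, until it first reaches the framing of $\Delta$. This is inadmissible transverse surgery on $\partial\Delta$.

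By Conway \cite{Co}, this surgery agrees with contact $(+1)$--surgery on $L$. The latter amounts to cutting along the fibre containing $L$ and regluing by the linear Dehn twist along $L$ \cite{DG}. The twist preserves the characteristic foliation. So $\xi^-$ is linear, and the dual knot is a closed leaf.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:general}]
We show that $W$ is standard by induction on $\chi(W)$. This number is at least $-2$, because $b_1(W)\le b_1(Y)\le3$.

By Proposition~\ref{p:easy}, we may assume that $\xi$ is of cusp type. By Theorem~\ref{t:current} and Propositions~\ref{p:alternative} and~\ref{p:cross}, we may assume that there is a disc as in Lemma~\ref{l:remove}. The fibre is still homologically essential in $W^-$, and $\chi(W^-)=\chi(W)-1$. So $W^-$ is standard.

The handle is attached along a meridian, so it is realized by blowups. Hence $W\cong X\setminus\nu D$, with fibres going to fibres. The sector of meridians of $D$ is $A$--invariant, and up to sign it contains a vector of the open quadrant $\{v_1<0<v_2\}$. So up to sign it contains the whole quadrant, and $W$ is standard.
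\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Looijenga \cite{Lo} associates to each smoothing of a cusp a Looijenga pair $(X,D)$, where $D$ is the resolution cycle of the dual cusp. The Milnor fibre is diffeomorphic to $X\setminus\nu D$; see \cite[\S2.4]{PS}. It has $b_1=0$, because the components of $D$ are independent in $H_2(X)$. Engel and Friedman \cite[Theorem 3.16 and its proof]{EF} show that every deformation type of pairs with this cycle arises from a smoothing.

Now let $W$ be a Stein filling with $b_1(W)=0$. A section of $Y$ is rationally null-homologous in $W$ and meets $F$ once, so $[F]\ne0$. Theorem~\ref{t:general} gives $W\cong X\setminus\nu D$. We must show that $D$ can be taken to be the dual cycle.

Since $b_1(Y)=1$, the intersection form of $D$ is nondegenerate. Let $b\in\{0,1\}$ be its positive index. For a cycle $D$ with $n$ components put $Q(D)=12-D^2-n$. Then
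\[
\chi(W)=Q(D),\qquad\sigma(W)=4-Q(D)-2b .
\]
Let $C$ be the resolution cycle of the cusp. The number $c_1^2-2\chi-3\sigma$ is the same for all almost complex fillings of $\xi$. Comparing $W$ with the resolution gives
\[
Q(C)+Q(D)=24-6b .
\]
Modulo $12$, the number $Q$ is the image of the boundary monodromy in the abelianization of $SL_2(\Z)$. Since $\partial\nu D=-\partial\nu C$, the left side is divisible by $12$. Hence $b=0$, and $D$ is negative definite.

Contract the $(-1)$--curves of $D$, which does not change its complement. The oriented boundary determines a minimal negative definite cycle \cite{Ne}. So $D$ is now the dual cycle, and $W$ is diffeomorphic to a Milnor fibre.
\end{proof}

\end{document}
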